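# Strip deformations with cusps, and the failure of the convexity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Danciger, Guéritaud and Kassel parameterized the lengthening deformations of a convex cocompact hyperbolic surface by its arc complex. They conjectured that the parameterization can be chosen to have a convex hypersurface as its image. We extend their theorem to all noncompact surfaces of finite type, using a maximum principle, and we obtain strip decompositions on the whole closed cone. This proves the Crooked Plane Conjecture with parabolics allowed. We then disprove the convexity conjecture for every convex cocompact surface of Euler characteristic at most −10.

## 1. Introduction

Let $S=\Gamma\backslash\mathbb H^2$ be a complete noncompact hyperbolic surface of finite type, with Euler characteristic $\chi<0$. It may be nonorientable, and each end is a cusp or a funnel. Let $\mathfrak g\cong\mathbb R^{2,1}$ be the space of Killing fields of $\mathbb H^2$. The space $H=H^1(\Gamma,\mathfrak g)$ has dimension $N=3|\chi|$. A cocycle $u$ defines an affine action
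$$\gamma\cdot v=\operatorname{Ad}(\gamma)v+u(\gamma)$$
on $\mathfrak g$, and we call $u$ *proper* if this action is properly discontinuous. Put
$$\overline C=\{u\in H: d\ell_\gamma(u)\ge0\text{ for all closed geodesics }\gamma\},\qquad C=\operatorname{int}\overline C,$$
where $\ell_\gamma$ denotes length.

An *arc* is an essential isotopy class of properly embedded lines. A *template* assigns to each arc $\alpha$ a geodesic representative, a point on it (the waist), and a width $m_\alpha>0$. As in [DGK], the representatives must intersect minimally. Inserting an infinitesimal strip with these data gives a class $f(\alpha)\in H$.

Extend $f$ linearly to positively weighted systems of disjoint arcs. Let $\widehat X$ be the space of weighted systems that *fill*, meaning that they cut $S$ into discs. Let $X\subset\widehat X$ consist of those of total weight 1.

### Previous results

Suppose that $S$ has no cusps. Goldman, Labourie and Margulis [GLM] showed that the proper classes form $C\cup-C$. The main theorem of Danciger, Guéritaud and Kassel [DGK, Theorem 1.5] says that $f:\widehat X\to C$ is a homeomorphism. They deduced the Drumm–Goldman Crooked Plane Conjecture in this case.

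With cusps, the Crooked Plane Conjecture is known in rank two [CDG]. In general rank, tameness is due to Choi, Drumm and Goldman [ChDG], and openness of properness to Choi [Ch]. Danciger, Guéritaud and Kassel announced an extension of their work to parabolics. To my knowledge its proof has not appeared, and [Ch] (June 2026) still cites it as an announcement.

For the boundary of $C$, Goldman, Labourie, Margulis and Minsky constructed examples using strips that accumulate on laminations (see the introduction of [DGK]). The idea of viewing limits of strips as parabolic strips appears in [DDGS]. Guéritaud and Panda [GP] describe the closed cone for surfaces with finite arc complex.

Finally, [DGK, Conjecture 1.6] proposes a strengthening of the main theorem: some template with all widths equal to 1 should make $f(X)$ a *convex hypersurface*, that is, part of the boundary of a convex set. Guéritaud [G] proved this for the one-holed torus and the three-holed sphere. For the latter he also showed that waists at the midpoints can fail.

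### New results

**Theorem A.** *Let $S$ be as above, with cusps allowed, and fix any template.*

1. *The map $f:\widehat X\to C$ is a homeomorphism.*
2. *Every $u\in\overline C$ is a nonnegative combination of template strips $f(\alpha)$ and at most $2N$ parabolic strips, along pairwise noncrossing simple geodesics. Each parabolic strip lies along a geodesic that comes out of an end and then stays in a compact set.*
3. *A class is proper if and only if it lies in $C\cup-C$. In that case the action has a fundamental domain bounded by finitely many disjoint crooked planes.*

By results of Fried–Goldman and Mess recalled in [DGK, §1.1], part 3 covers every Margulis spacetime with finitely generated nonabelian free fundamental group.

**Theorem B.** *Let $S$ be convex cocompact with $\chi\le-10$. Suppose that a template satisfies*
$$\text{each bounded subset of $H$ contains $f(\alpha)$ for only finitely many arcs $\alpha$.}\tag{D}$$
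*Then $f(X)$ is not a convex hypersurface. Condition (D) holds whenever the widths are bounded below. In particular, [DGK, Conjecture 1.6] is false for $S$.*

Thus the conjecture fails for every convex cocompact metric on all but finitely many topological types. Some hypothesis like (D) is needed, because suitably small widths put $f(X)$ in a hyperplane [DGK, §2.3]. I do not decide the remaining small cases of the conjecture, and no uniqueness is claimed in Theorem A(2).

Besides standard hyperbolic geometry and the formalism of [DGK, §§4, 7.1], we use two results:

* $\widehat X$ is a topological $N$-manifold. This purely topological fact is due to Harer and Penner; see [DGK, §1.2].
* If $u$ is proper, then $u\in\overline C\cup-\overline C$. This is Margulis's opposite sign lemma [M], interpreted as in [GM]; see also [CD].

## 2. Strips and their limits

### Components and jumps

The tangential component of a Killing field $v$ along an oriented geodesic $\sigma$ is constant. Denote it by $\sigma(v)$. In the upper half-plane, if $v=(p+qz+rz^2)\partial_z$ and $\sigma$ runs from $x$ to $y$, then
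$$\sigma(v)=\frac{2p+q(x+y)+2rxy}{y-x},\qquad\text{or}\quad\sigma(v)=q+2rx\ \text{ if }y=\infty.\tag{1}$$
If $\sigma$ is the oriented axis of $\gamma$, then by [GM]
$$d\ell_\gamma(u)=\sigma(\gamma\cdot v-v)\quad\text{for every }v\in\mathfrak g.\tag{2}$$

A strip along a transversely oriented geodesic $e$ is described by its *jump* $J_e$, the motion of the positive side relative to the negative side. If $e$ is the imaginary axis, with positive side on the right, then
$$J_e=(a-bz^2)\partial_z,\qquad a,b\ge0.$$
The *thickness* of the strip at $iy$ is the length $a/y+by$ of this field. If $a,b>0$, we have an ordinary strip of width $2\sqrt{ab}$. If $a>0=b$, we have a *parabolic strip* with *tip* $\infty$. An ordinary strip is the sum of two parabolic strips.

We say that $\sigma$ *weakly crosses* $e$ if, in these coordinates, it runs from $-s$ to $t$ with $s,t\in[0,\infty]$. Then
$$\sigma(J_e)=\frac{2(a+bst)}{s+t}\ge0,\tag{3}$$
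and the inequality is strict for a transverse crossing.

Given strips on $S$, fix a base point of $\mathbb H^2$ off their lifts. For $z$ off the lifts, let $\Phi(z)$ be the sum of the jumps across the lifts separating the base point from $z$. Then
$$\Phi(\gamma z)=\gamma\cdot\Phi(z)$$
for a cocycle $u$ representing the strip deformation [DGK, §4]. By (2) and (3), $u\in\overline C$. Moreover, $d\ell_\gamma(u)=0$ exactly when $\gamma$ crosses none of the strips.

### Ends and parabolic strips

A *lifted end* is a parabolic fixed point or a *funnel interval*, that is, a component of the complement of the limit set in $\partial\mathbb H^2$. Call the lifts of template geodesics *lines*. Minimal intersection has the following consequence.

**(T)** At most one line joins two given lifted ends. Distinct lines sharing a lifted end are disjoint. If that end is a funnel interval, their endpoints in it are distinct.

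Let $S_0$ be the compact surface obtained from the convex core by removing small horoball neighbourhoods of the cusps. Choose them so small that a simple geodesic meeting the closure of one runs straight into the cusp.

Let $\nu$ be a unit vector at $\partial S_0$ pointing strictly inward, and perpendicular to $\partial S_0$ if it is based on a horocycle. Let $\rho_\nu:\mathbb R\to S$ be its geodesic. Define $g(\nu)\in\overline C$ to be the class of the parabolic strip along $\rho_\nu$ with thickness $e^{-t}$ at time $t$.

The sum defining $\Phi$ converges in this case. Indeed, the number of lifts of $\rho_\nu([k,k+1])$ meeting a fixed ball is bounded independently of $k$, and is zero for very negative $k$. Their jumps have norm $O(e^{-k})$. Hence $\Phi$ is bounded on compact sets. These bounds are locally uniform in $\nu$, so $g$ is continuous by dominated convergence.

If the template geodesic $\alpha$ has length $\ell(\alpha)$ in $S_0$ and entering vectors $\nu,\nu'$, then
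$$f(\alpha)=a\,g(\nu)+b\,g(\nu'),\qquad 4ab=m_\alpha^2e^{\ell(\alpha)}.\tag{4}$$

Let $\mathcal K$ be the closure of the set of entering vectors of template geodesics. It is compact, and $\rho_\nu$ is simple for $\nu\in\mathcal K$. Every vector in $\mathcal K$ points strictly inward: by (T), each line at a funnel interval is trapped between consecutive translates of one fixed line there.

There is a linear form $\Pi$ on $H$ that is positive on $g(\mathcal K)$. To construct it, add one form for each end. For a funnel, take the length derivative of its boundary. For a cusp with generator $\gamma(z)=z+1$, take minus the $z^2$-coefficient of $u(\gamma)$. This form vanishes on coboundaries and can be computed from $\Phi(z+1)-\Phi(z)$ with $z$ high in the cusp. Each of these forms is nonnegative on $g(\nu)$, and is positive if $\rho_\nu$ comes from the corresponding end. By compactness,
$$\Big\|\sum d_jg(\nu_j)\Big\|\asymp\sum d_j\qquad(d_j\ge0,\ \nu_j\in\mathcal K).\tag{5}$$
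Only finitely many arcs have bounded length. So (4) and (5) show that widths bounded below imply (D).

**Lemma 1.** *Let $x_n\in\widehat X$ and $f(x_n)\to u$. After passing to a subsequence,*
$$u=\sum_\alpha c_\alpha f(\alpha)+\sum_jd_jg(\nu_j),\qquad c_\alpha,d_j\ge0,\tag{6}$$
*with at most $2N$ vectors $\nu_j\in\mathcal K$, each satisfying $\rho_{\nu_j}([0,\infty))\subset S_0$. No two geodesics in (6) cross. Moreover:*

*(a) If (D) holds, the total weight of $x_n$ tends to $\sum c_\alpha$.*

*(b) If $(x_n)$ has no subsequence converging in $\widehat X$, then $u$ is not proper.*

*Proof.* List the at most $N$ arcs of $x_n$. We may assume that each entry of the list is either constant or runs through pairwise distinct arcs. Split the nonconstant entries by (4). By (5), all coefficients are bounded. Passing to limits gives (6), and no crossings appear because crossing is an open condition.

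If some $\rho_{\nu_j}$ left $S_0$ at a positive time, all nearby template geodesics would have lifts joining the same two lifted ends. The corresponding entry would then be eventually constant, a contradiction. Under (D), the weights of the nonconstant entries tend to zero by (5). This proves (a).

For (b), suppose first that all entries are constant. Then the arcs with $c_\alpha>0$ do not fill. Some complementary region of their lifts has an infinite stabilizer, which fixes the value of $\Phi$ on that region.

Otherwise some $\rho_{\nu_j}$ occurs, possibly with $d_j=0$. It accumulates on a complete geodesic $\lambda\subset S_0$, which is disjoint from all geodesics in (6). Thus $\Phi$ has a constant value $v$ on a lift $\tilde\lambda$. Take $z_n\to\infty$ on $\tilde\lambda$ and $\gamma_n\in\Gamma$ with $\gamma_nz_n$ bounded. Then $\gamma_n\cdot v=\Phi(\gamma_nz_n)$ is bounded, so $u$ is not proper. ∎

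## 3. A maximum principle

The idea of maximizing the speed along the arcs comes from [DGK, §5.1], where it is applied to a single triangulation. Here we use it to compare two arbitrary systems.

**Proposition 2.** *The map $f$ is injective on weighted arc systems.*

*Proof.* Suppose not. After subtracting common weights, we obtain weighted systems $P,P'$ with $f(P)=f(P')$, with no common arc, and not both empty. Subtract their maps $\Phi$ and add a suitable constant. This gives a piecewise constant map with
$$\Phi(\gamma z)=\operatorname{Ad}(\gamma)\Phi(z).$$
In this proof, "line" means a lift of an arc of $P\cup P'$.

By (3), along an oriented geodesic $\sigma$ the function $\sigma(\Phi)$ increases at $P$-lines and decreases at $P'$-lines. This also makes sense when $\sigma$ is itself a line, since its own jump has zero component along it.

Each line crosses finitely many others. For an oriented line $e$, let $\tau(e)$ be the final value of $e(\Phi)$. The initial value is $-\tau(\bar e)$, where $\bar e$ is $e$ reversed. Therefore
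$$\tau(e)+\tau(\bar e)\le0\ \text{ on $P$-lines},\qquad\tau(e)+\tau(\bar e)\ge0\ \text{ on $P'$-lines}.$$
There are finitely many orbits of lines, so $M=\max|\tau|$ exists. By these inequalities, either $\tau=M$ on some $P'$-line or $\tau=-M$ on some $P$-line. Exchanging $P$ and $P'$ if necessary, assume that $\tau(e)=M$ for a $P'$-line $e$.

Normalize $e$ to run from $0$ to $\infty$. Let $\Phi_-,\Phi_+$ be the values of $\Phi$ immediately to its left and right near $\infty$. Both have $z$-coefficient $M$. Their $z^2$-coefficients satisfy $r_+>r_-$, since $e$ is a $P'$-line. After a reflection if necessary, $r_+>0$. By (1),
$$\text{the upward component of $\Phi_+$ along the vertical at any $y>0$ exceeds $M$.}\tag{7}$$
If $\infty$ is a cusp, the next vertical line to the right has $\tau>M$, a contradiction.

So $\infty$ lies in a funnel interval $I$. The system $P'$ lengthens the boundary of this funnel, hence so does $P$. Let $e_1$ be the first $P$-line at $I$ to the right of $e$. Its endpoints are $0<y_1<x_1$, with $[x_1,\infty]\subset I$. Let $I'$ be the lifted end containing $y_1$. By (T), $I'\subset(0,\infty)$.

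Let $e_2$ be the line adjacent to $e_1$ among all lines at $I'$, on the side of $e_1$ containing $\infty$. By (T), it does not end in $I$. So its endpoints $y_2\in I'$ and $x_2$ satisfy $x_2<y_2\le y_1$. Orient $e_i$ from $y_i$ to $x_i$, and put $d_i=|x_i-y_i|$.

The affine function
$$y\longmapsto(y-x_1)(y-y_1)-(y-x_2)(y-y_2)$$
has a unique zero $y$. It lies strictly between $y_2$ and $y_1$, unless $I'$ is a cusp, in which case $y=y_1=y_2$. Let $\sigma$ be the upward vertical at $y$. Formula (1) gives an identity of linear forms on $\mathfrak g$:
$$\sigma=\frac{d_1e_1+d_2e_2}{d_1+d_2+2(y_1-y_2)}.$$
Near $I'$, between $e_1$ and $e_2$, the map $\Phi$ has a constant value $v$, and $e_i(v)=-\tau(\bar e_i)\le M$. Thus the initial value $\sigma(v)$ of $\sigma(\Phi)$ is at most $M$.

No $P$-line crosses $\sigma$. Such a line would have one endpoint to the left of $y$ and one to the right. It cannot cross $e_1$ or share a funnel endpoint with it, so its right endpoint would lie in $(y,y_1)$ or in $(x_1,\infty)$. These possibilities are excluded by the choices of $e_2$ and $e_1$ respectively.

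Hence $\sigma(\Phi)$ is nonincreasing, and $\sigma(\Phi_+)\le M$. This contradicts (7). ∎

## 4. Proof of Theorem A

The lines of a filling system cut $\mathbb H^2$ into finite-sided *tiles*, which fall into finitely many orbits.

**Lemma 3.** *For each $x\in\widehat X$ there is $\eta>0$ with the following property. If $\sigma$ weakly crosses $k$ consecutive lines $e_1,\dots,e_k$ of $x$, then $\sum\sigma(J_{e_i})\ge\eta\lfloor k/2\rfloor$.*

*Proof.* When $a,b>0$, expression (3) extends to a continuous function $[0,\infty]^2\to[0,\infty]$. It vanishes only when $\sigma=e$ as an unoriented geodesic. So it is bounded below outside any neighbourhood of $e$. Two distinct sides of a tile have disjoint neighbourhoods in the space of geodesics, and there are finitely many orbits of such pairs. ∎

**Lemma 4.** *Every $u\in C$ is proper.*

*Proof.* Choose $x\in\widehat X$ with weights so small that $u-f(x)\in\overline C$. Only finitely many closed geodesics cross $x$ a bounded number of times. Hence (2) and Lemma 3 give $d\ell_\gamma(u)\to\infty$ as $\ell_\gamma\to\infty$.

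Suppose that $v_n$ and $\gamma_n\cdot v_n$ are bounded for distinct elements $\gamma_n$. We may assume that $\gamma_n^{\pm1}o\to\zeta^\pm\in\partial\mathbb H^2$ for a base point $o$. Multiplying the $\gamma_n$ on the left by a fixed element, we may also assume that $\zeta^+\ne\zeta^-$. Then, for large $n$, the $\gamma_n$ have axes $\sigma_n$ that converge, and their translation lengths tend to infinity. But $d\ell_{\gamma_n}(u)=\sigma_n(\gamma_n\cdot v_n-v_n)$ is bounded, a contradiction. ∎

**Parts 1 and 2.** By Proposition 2 and invariance of domain, $f$ embeds $\widehat X$ as an open subset of $H$. This subset lies in $\overline C$, hence in $C$. It is closed in $C$ by Lemmas 1(b) and 4. Since $C$ is convex, $f(\widehat X)=C$. Since $C$ is dense in $\overline C$, Lemma 1 gives part 2.

**Part 3.** Lemma 1(b) shows that no point of $\partial C$ is proper. Together with Lemma 4 and the opposite sign lemma, this proves the properness criterion.

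For the fundamental domain, we may conjugate by $v\mapsto-v$ and assume that $u=f(x)$ with $x\in\widehat X$. We follow [DGK, §7.4], now allowing asymptotic lines.

For a transversely oriented line $e$ of $x$, let $\mathcal H_0(e)$ consist of $0$ and the Killing fields with a nonrepelling fixed point in the closed positive half-disc of $e$. This is a closed half-space bounded by a crooked plane. Reversing the transverse orientation gives the opposite half-space [DGK, §7.1]. Put
$$\mathcal H(e)=\mathcal H_0(e)+v_e,$$
where $v_e$ is the average of the two values of $\Phi$ beside $e$. This family is equivariant.

*Disjointness.* Let $e,e'$ be distinct lines oriented away from each other. Suppose that $v+v_e=v'+v_{e'}$, with $v\in\mathcal H_0(e)$ and $v'\in\mathcal H_0(e')$. Let $\zeta,\zeta'$ be the corresponding fixed points, chosen arbitrarily in the half-disc for a zero field. The difference $v_e-v_{e'}$ is a positive combination of the jumps across $e'$, $e$ and the intermediate lines, all oriented from $e'$ towards $e$.

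If $\zeta\ne\zeta'$, let $\sigma$ be the geodesic through them, directed from $\zeta'$ to $\zeta$. Then $\sigma(v)\ge0\ge\sigma(v')$, while $\sigma(v_e-v_{e'})>0$ by Lemma 3. This is a contradiction.

If $\zeta=\zeta'$, this point is a common endpoint of all these lines. Place it at $\infty$. Then $v$ and $v'$ have no $z^2$-term, while all the jumps have nonzero $z^2$-terms of the same sign. This is again a contradiction. Hence $\mathcal H(e)\cap\mathcal H(e')=\emptyset$.

*Exhaustion.* Fix $z$ inside a tile. Let $e$ be the $k$-th line along a ray from $z$, oriented away from $z$, and let $w\in\mathcal H(e)$. Take $\sigma$ through $z$, directed towards the relevant fixed point of $w-v_e$. Lemma 3 gives
$$\sigma(w-\Phi(z))\ge\tfrac{\eta}{2}\lfloor k/2\rfloor.$$
So $k$ is bounded in terms of $w$.

For a tile $D$, let $R_D$ be the intersection of the $\mathcal H(e)$ over its sides, oriented inward. Given $w\in\mathfrak g$, start at any tile and cross a side whenever $w$ lies strictly beyond its crooked plane. By the bound on $k$, this process stops, so the $R_D$ cover $\mathfrak g$. By disjointness, they have disjoint interiors and the same adjacencies as the tiles.

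Choose a connected union of tiles containing one from each orbit. The union of their regions $R_D$ is the required fundamental domain. ∎

## 5. An inequality forced by convexity

From now on, assume that $S$ is convex cocompact, that (D) holds, and that $f(X)$ is a convex hypersurface.

Let $\varphi(u)$ be the total weight of $f^{-1}(u)$. This is a continuous homogeneous function on $C$, and $f(X)=\{\varphi=1\}$.

The function $\varphi$ is concave or convex. To see this, let $\varphi_\Delta$ be the linear form agreeing with $\varphi$ on the cone of a triangulation $\Delta$. The hyperplane $\{\varphi_\Delta=1\}$ supports $f(X)$, so $\varphi_\Delta-\varphi$ has constant weak sign on $C$. If this sign can be taken to be the same for all $\Delta$, then $\varphi$ is the minimum or the maximum of the $\varphi_\Delta$. Otherwise two adjacent triangulations satisfy $\varphi_\Delta\ge\varphi\ge\varphi_{\Delta'}$. These forms agree at a point of the open set $C$, so they coincide, and $\varphi$ is linear.

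Let $Y$ be an embedded four-holed sphere with geodesic boundary $c,\gamma_0,\gamma_1,\gamma_2$. Assume that $c$ bounds a funnel and that the $\gamma_i$ lie in the interior of the convex core. Let $Y^+$ be the union of $Y$ and that funnel. Take disjoint arcs $\delta_0,\delta_1,\delta_2$ in $Y^+$ such that $\delta_i$ cuts off an annulus $A_i$ around $\gamma_i$. What remains of $Y^+$ is a triangle.

Lift this triangle to $\mathbb H^2$. Beyond its side $\tilde\delta_i$ lies a lift of $A_i$, bounded by a lift $\tilde\gamma_i$ of $\gamma_i$. Choose either endpoint $\xi_i$ of $\tilde\gamma_i$. Let $J_i$ be the template jump across $\tilde\delta_i$. For $i=1,2$, let $\sigma_i$ be the geodesic from $\xi_0$ to $\xi_i$, and put
$$s_i=\frac{|\sigma_i(J_0)|}{|\sigma_i(J_i)|}>0.$$

**Proposition 5.** *For all these choices, $s_1+s_2\ge1$.*

*Proof.* We compute the limit of $\varphi$ at certain points of $\partial C$.

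**Step 1: two linear forms.** Let $Z_i$ be the component of the preimage of $S\setminus Y^+$ adjacent to $\tilde\gamma_i$. Its stabilizer is nonelementary. Let $E\subset H$ consist of the classes that vanish on all three stabilizers. For a cocycle representing $u\in E$, the stabilizer of $Z_i$ has a unique affine fixed point $T_i$. Define linear maps on $E$ by
$$T(u)=(T_1-T_0,\ T_2-T_0),\qquad\Lambda_i(u)=\sigma_i(T_i-T_0)\quad(i=1,2).$$

A strip deformation supported in $Y^+$ lies in $E$, and $T_i$ is the value of $\Phi$ on $Z_i$. So $T_i-T_0$ is the sum of the jumps across the lifts separating $Z_0$ from $Z_i$.

By (3), if $\rho_\nu\subset Y^+$, then $\Lambda_i(g(\nu))\ge0$, with equality exactly when no lift of $\rho_\nu$ crosses $\sigma_i$. Here a lift whose tip is an endpoint of $\sigma_i$ contributes zero. We also have
$$\Lambda_i(f(\delta_0))=|\sigma_i(J_0)|,\quad\Lambda_i(f(\delta_i))=|\sigma_i(J_i)|,\quad\Lambda_i(f(\delta_{3-i}))=0.\tag{8}$$

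**Step 2: four special rays.** Consider the following four geodesics coming from the funnel. For each $i=0,1,2$, take one in $A_i$ spiralling to $\gamma_i$ in the direction $\xi_i$. Take a fourth that starts in the corner of the triangle opposite $\delta_0$ and spirals to $\gamma_0$ in the direction $\xi_0$.

Call a geodesic *special* if it is obtained from one of these by moving its initial endpoint within its funnel interval. There are thus four types. Four noncrossing special geodesics, one of each type, cut the interior of $Y^+$ into two quadrilaterals. The $i$-th quadrilateral has two opposite funnel corners, joined by the arc $\delta_i$, and two ideal vertices, joined by the projection of $\sigma_i$.

Cutting instead along the projections of $\sigma_1$ and $\sigma_2$ leaves an annulus with four spikes. A geodesic from the funnel that stays in this annulus must enter a spike. Hence, for $\rho_\nu\subset Y^+$,
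$$(\Lambda_1+\Lambda_2)(g(\nu))=0\iff\rho_\nu\text{ is special}.$$

Choose classes $g_1,\dots,g_4$ of special parabolic strips, one of each type. Up to a positive factor, $T(g_k)$ depends only on the type. These four vectors are linearly independent, as we now check.

Let $v_i$ be a nonzero parabolic field fixing $\xi_i$. For the geodesic in $A_i$, the lifts separating any two of $Z_0,Z_1,Z_2$ have tip $\xi_i$ and separate $Z_i$ from the other two. For the fourth geodesic, all such lifts have tip $\xi_0$, and exactly one separates $Z_1$ from $Z_2$. So, up to nonzero factors, the four vectors are
$$(v_0,v_0),\quad(v_1,0),\quad(0,v_2),\quad(\mu v_0,\mu'v_0),\qquad\mu\ne\mu'.$$
They are independent because neither $v_1$ nor $v_2$ is proportional to $v_0$.

**Step 3: a gap.** Let $\mathcal K_Y=\{\nu\in\mathcal K:\rho_\nu\subset Y^+\}$, which is compact. We claim that the special vectors form an open subset of it.

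Normalize a special lift to run from $x>0$ to $\infty$, with the boundary geodesic to which it spirals on the imaginary axis. A nearby lift from $\mathcal K_Y$ cannot end at a negative number, since it would leave $Y^+$. It cannot end at a large positive number, since it would cross its translate under the boundary holonomy. So it ends at $\infty$ and is special.

By compactness, $(\Lambda_1+\Lambda_2)\circ g$ has a positive lower bound on the nonspecial vectors of $\mathcal K_Y$.

**Step 4: boundary values of $\varphi$.** Put
$$u_\varepsilon=g_1+g_2+g_3+g_4+\varepsilon f(\delta_0).$$
We claim that, for all sufficiently small $\varepsilon\ge0$,
$$\varphi(u)\longrightarrow\varepsilon(s_1+s_2)\qquad\text{as }u\to u_\varepsilon\text{ in }C.\tag{9}$$
By Lemma 1(a), it suffices to show that $\sum c_\alpha=\varepsilon(s_1+s_2)$ in every decomposition (6) of $u_\varepsilon$. Discard its zero terms.

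The class $u_\varepsilon$ lengthens none of the $\gamma_i$, and no funnel boundary other than $c$. So all terms are supported in $Y^+$. Split the arc terms by (4). Since $(\Lambda_1+\Lambda_2)(u_\varepsilon)=O(\varepsilon)$, Step 3 shows that the nonspecial terms have total coefficient $O(\varepsilon)$, uniformly over all decompositions.

The image under $T$ of the special terms is therefore $\sum T(g_k)+O(\varepsilon)$. By linear independence, all four types occur when $\varepsilon$ is small. Every other geodesic in the decomposition lies in one of the two resulting quadrilaterals, so it is special, $\delta_1$, or $\delta_2$. Applying $\Lambda_i$ and (8) gives $c_{\delta_i}=\varepsilon s_i$. This proves (9).

**Step 5: conclusion.** Let $\Delta$ be a triangulation containing $\delta_0$, with unit weights, and put $w_n=f(\Delta)/n$. Then
$$u_\varepsilon+2w_n=(u_0+w_n)+(\varepsilon f(\delta_0)+w_n).$$
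All three vectors lie in $C$. Their $\varphi$-values tend to $\varepsilon(s_1+s_2)$, $0$ and $\varepsilon$ respectively. If $\varphi$ is concave, it is superadditive, and $s_1+s_2\ge1$ follows.

If $\varphi$ were convex, we would get $s_1+s_2\le1$, hence $s_1<1$, for every labelling. This is impossible, because exchanging the labels $0$ and $1$ replaces $s_1$ by $1/s_1$. ∎

## 6. Proof of Theorem B

Keep the assumptions of §5, and suppose that $\chi\le-10$. We will find infinitely many arcs with bounded $f(\alpha)$, contradicting (D).

### A family of arcs

Cutting the handles of the convex core, or removing its Möbius bands, gives a sphere with $2-\chi\ge12$ holes. So the core contains an incompressible twelve-holed sphere $\Sigma$, one of whose boundary curves $c$ bounds a funnel.

Orient $c$. Choose a spine $G$ of $\Sigma$ consisting of $c$ and ten loops $h_1,\dots,h_{10}$, each surrounding one hole. The loops are attached in order at four vertices of $c$, in groups of $3,2,3,2$. Orient each loop so that its initial half-edge precedes its terminal half-edge along $c$.

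Define the following *blocks*, based at the four vertices respectively, for $m,n\ge1$:
$$U_m=h_1(h_2h_3)^mh_2(h_2h_3)^{-m},\qquad W=h_4h_5,$$
$$V_n=h_6(h_7h_8)^nh_7(h_7h_8)^{-n},\qquad W'=h_9h_{10}.$$
Each block is cyclically reduced. Each represents a simple arc from $c$ to $c$ surrounding exactly two holes, because $U_m$ and $V_n$ are images of $h_1h_2$ and $h_6h_7$ under Dehn twists.

A *chain* is a concatenation of blocks at distinct vertices, joined by positive segments of $c$ that together go less than once around $c$. Vertices may be skipped. Every chain is a reduced path in $G$ and represents an oriented simple arc.

Reversing $c$ and all the blocks preserves these properties. We call this symmetry *reversal*.

For a chain $\alpha$, let $L(\alpha)$ and $R(\alpha)$ be the logarithms of the thickness of its strip where it enters and leaves the convex core. With the notation of (4), writing $\ell=\ell(\alpha)$,
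$$L(\alpha)=\log(a+be^{-\ell}),\qquad R(\alpha)=\log(b+ae^{-\ell}).$$
Put
$$\kappa(\alpha)=\max(L(\alpha),R(\alpha))-\ell(\alpha)\le\min(L(\alpha),R(\alpha)).$$
By (5),
$$\|f(\alpha)\|\asymp e^{\max(L(\alpha),R(\alpha))}.\tag{10}$$

### Estimates

Below, $O(1)$ may depend on $S$, $G$ and the template, but not on the chains. A component $\widetilde G$ of the preimage of $G$ is a quasi-isometrically embedded tree in $\mathbb H^2$. Its reduced paths therefore stay uniformly close to geodesics, and distances between three points in order on such a path add up to $O(1)$.

**Lemma 6.** *Lift a chain $\alpha$ to a path from $o$ to $o'$ in $\widetilde G$, and let $J$ be the jump across the corresponding line. Then $\ell(\alpha)=d(o,o')+O(1)$. If $\sigma$ crosses this line and has both endpoints in the limit set, then*
$$\log|\sigma(J)|=\max\big(L(\alpha)+d(\sigma,o'),\ R(\alpha)+d(\sigma,o)\big)-\ell(\alpha)+O(1).$$

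*Proof.* Let $\tilde c$ be the lift of $c$ through $o$, and $I$ its funnel interval. The reduced path leaves $\tilde c$ immediately. Hence the far endpoint of the line stays in a fixed compact subset of $\partial\mathbb H^2\setminus\overline I$. By (T), the line is trapped between two fixed lines at $I$. So its initial endpoint stays in a compact subset of $I$.

It follows that the line crosses $\tilde c$ at bounded distance from $o$. Also, every geodesic from its initial endpoint to a point of the convex hull of the limit set passes boundedly close to $o$. The same statements hold at $o'$. This proves the length estimate.

Split $J$ into two parabolic fields as in (4). At a point $z$ of the convex hull, the preceding paragraph shows that their lengths are comparable to
$$ae^{-\ell+d(z,o')}\qquad\text{and}\qquad be^{-\ell+d(z,o)}.$$
By (3), the component of either field along $\sigma$ is, up to a common sign, the minimum of its length on $\sigma$. This gives the formula with $\log a,\log b$ in place of $L,R$. Replacing them by $L,R$ changes the maximum by $O(1)$, since $|d(\sigma,o)-d(\sigma,o')|\le\ell+O(1)$. ∎

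**Lemma 7.** *There is $K>0$ such that, whenever $\alpha$, $\alpha'$ and $\beta=\alpha\alpha'$ are chains, we have $|\ell(\beta)-\ell(\alpha)-\ell(\alpha')|\le K$ and:*

*(a) $L(\beta)\le L(\alpha)+K$, or $L(\alpha')\le\kappa(\alpha)+K$;*

*(b) $R(\beta)\le R(\alpha)+\ell(\alpha')+K$, or $L(\alpha')\le R(\alpha)+K$;*

*(c) $\min(R(\alpha),R(\beta))\le R(\alpha')+K$.*

*Proof.* The length estimate follows from Lemma 6.

A regular neighbourhood of the union of $c$ and disjoint representatives of $\alpha,\alpha'$ is a four-holed sphere. Each of its three boundary curves other than $c$ has at least two holes of $\Sigma$ on each side. These curves are pairwise nonisotopic. So Proposition 5 applies, with
$$(\delta_0,\delta_1,\delta_2)=(\alpha,\beta,\alpha').$$

The curves $\gamma_0$ and $\gamma_2$ are obtained by closing $\alpha$ and $\alpha'$ along $c$ in the negative direction. For a single block, no segment is added. The curve $\gamma_1$ is obtained by closing $\beta$ in the positive direction. All three closed paths are cyclically reduced.

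Lift $\beta$ so that $\alpha$ runs from $o_1$ to $o_2$ and $\alpha'$ runs from $o_2'$ to $o_3$. Then $d(o_2,o_2')=O(1)$. The periodic paths in $\widetilde G$ corresponding to $\tilde\gamma_0,\tilde\gamma_1,\tilde\gamma_2$ meet $[o_1,o_3]$ in
$$[o_1,o_2],\qquad[o_1,o_3],\qquad[o_2',o_3]$$
respectively. The backward rays of the first two leave $o_1$ along different edges.

First choose all three $\xi_i$ to be backward endpoints. The tree paths corresponding to $\sigma_1$ and $\sigma_2$ meet $[o_1,o_3]$ in $\{o_1\}$ and $[o_1,o_2']$. Lemma 6 gives
$$\log s_1=L(\alpha)-L(\beta)+O(1),\qquad\log s_2=\kappa(\alpha)-L(\alpha')+O(1).$$
By Proposition 5, one of $s_1,s_2$ is at least $1/2$. This proves (a).

Next choose $\xi_0,\xi_1$ forward and $\xi_2$ backward. The two intersections are now $[o_2,o_3]$ and $[o_2,o_2']$. Lemma 6 gives
$$\log s_1\le R(\alpha)-R(\beta)+\ell(\alpha')+O(1),\qquad\log s_2=R(\alpha)-L(\alpha')+O(1).$$
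This proves (b).

By reversal, (a) says that $R(\beta)\le R(\alpha')+K$ or $R(\alpha)\le\kappa(\alpha')+K$. Since $\kappa\le R$, this proves (c). ∎

### The contradiction

By (D) and (10), $\max(L(V_n),R(V_n))\to\infty$. Reversal exchanges $L$ with $R$ and exchanges the roles of $W$ and $W'$. So, after passing to a subsequence, we may assume that $L(V_n)\to\infty$.

Apply (c) to the pair $(U_m,W)$. One of $U_m$ and $U_mW$ has $R\le R(W)+K$. The lengths of both tend to infinity with $m$. We can therefore fix a chain $\alpha$ of one of these two forms such that
$$R(\alpha)-\ell(\alpha)+2K<L(W')-K.\tag{11}$$

Put $\beta_n=\alpha V_n$. Since $\alpha$ is fixed and $L(V_n)\to\infty$, the second alternatives in (a) and (b) fail for the pair $(\alpha,V_n)$ when $n$ is large. Hence
$$L(\beta_n)\le L(\alpha)+K,\qquad R(\beta_n)\le R(\alpha)+\ell(V_n)+K.$$
Using (11) and $\ell(\beta_n)\to\infty$, we obtain for large $n$
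$$\kappa(\beta_n)\le\max\big(L(\alpha)+K-\ell(\beta_n),\ R(\alpha)-\ell(\alpha)+2K\big)<L(W')-K.$$

Thus the second alternative in (a) also fails for the pair $(\beta_n,W')$, and
$$L(\beta_nW')\le L(\beta_n)+K\le L(\alpha)+2K.$$
By (c), one of $\beta_n$ and $\beta_nW'$ has $R\le R(W')+K$.

We have found arcs of arbitrarily large length for which both $L$ and $R$ are bounded above. By (10), their images under $f$ are bounded. This contradicts (D) and proves Theorem B. ∎
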